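\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,cite}

\newcommand{\ii}{{\rm i}}
\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Gb}{\Gamma_b}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}

\begin{document}

\title[A beta integral for conformal blocks]
{A beta integral for conformal blocks and the four-point amplitude
of two-dimensional strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A four-point Virasoro conformal block with central charge $c\geq25$ is integrated
in closed form against an Euler weight. This beta integral gives the exact value of
the integral of the Liouville four-point function, coupled to a free boson, over the
moduli space. At $c=25$ the result is the matrix model formula for the tree-level
four-point amplitude of the $c=1$ string.
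\end{abstract}

\maketitle

Fix $0<b\leq1$ and set $Q=b^{-1}+b$, $\hat Q=b^{-1}-b$, $\Lambda=b\Z_{\geq0}+b^{-1}\Z_{\geq0}$.
The double gamma function $\Gb(x)=\Gamma_{1/b}(x)$, normalized by $\Gb(Q/2)=1$, has no
zeros, has poles at the points of $-\Lambda$, and satisfies
\begin{equation}\label{G}
\Gb(x+b)=\frac{\sqrt{2\pi}\,b^{bx-1/2}}{\Gamma(bx)}\Gb(x),\qquad
\Gb(x+b)\Gb(x+b^{-1})=x\,\Gb(x)\Gb(x+Q).
\end{equation}
The ratio $S_b(x)=\Gb(x)/\Gb(Q-x)$ is the hyperbolic gamma function
$\gamma^{(2)}(x;b,b^{-1})$. It obeys $S_b(x+b)=2\sin(\pi bx)S_b(x)$.
Each sign $\pm$ in an argument of $\Gb$ or $S_b$ stands for a product over both
choices. For example, we put
$$
\mu(P)=1/S_b(\pm2P)=-4\sin(2\pi bP)\sin(2\pi P/b).
$$
The letter $C$ denotes constants, and $\ell(y)=1+\max(0,-\log|y|)$.
The standard asymptotics of $S_b$ in a vertical strip and its difference equation give
\begin{equation}\label{S}
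\log|S_b(x)|=\pi|\im x|\,(\re x-Q/2)+O\big((1+|\re x|)\,\ell(\im x)\big).
\end{equation}
If $x$ keeps a positive distance from $(-\infty,0]$, the upper bound holds without
the factor $\ell$. We need two known degenerations of the hyperbolic beta integral
\cite{Sto,Bult}:
\begin{align}\label{AW}
&\int_0^\infty\mu(\ii y)\prod_{j=1}^4S_b(a_j\pm\ii y)\,dy
=\frac{\prod_{i<j}S_b(a_i+a_j)}{S_b(\sum_j a_j)},\qquad \re a_j>0,\ \ \re\sum_j a_j<Q,\\
\label{Saal}
&\int_{-\ii\infty}^{\ii\infty}\prod_{j=1}^3S_b(a_j+\xi)S_b(a'_j-\xi)\frac{d\xi}{\ii}
=\prod_{i,j=1}^3S_b(a_i+a'_j),\qquad \sum_j(a_j+a_j')=Q,
\end{align}
where the contour in (\ref{Saal}) separates the two families of poles.

Sarkissian and Spiridonov \cite{SS} studied such integrals at $b\to1$ and pointed to
Liouville theory with central charge $c=25$ as a field of application. That theory is
the main ingredient of the $c=1$ string, whose amplitudes are integrals of Liouville
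correlation functions over moduli spaces. They are expected to equal elementary
expressions coming from a matrix model \cite{MPR}. For four points on the sphere and
any $c\geq25$, the value was predicted by Di Francesco and Kutasov \cite{DK}, who
extrapolated from resonant momenta. The prediction is supported by ground ring arguments
\cite{BZ,KP} and, at $c=25$, by numerical integration \cite{BRY}, but we know of no
proof for generic momenta. We prove it here (Theorem 2). The main step is a beta
integral for a single conformal block (Theorem 1), which appears to be new.
Two known properties of the blocks, (Z) and (F) below, are quoted without proof.

\medskip

Let $c=1+6Q^2$, $\Delta(P)=Q^2/4-P^2$, $\Delta_i=\Delta(P_i)$ and
$P_{m,n}=(mb+n/b)/2$. The conformal block with internal momentum $P$ and
momenta $P_1,P_2,P_3,P_4$ at the points $z,0,\infty,1$ has the form
\begin{equation}\label{block}
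\F_P(z)=(16q)^{-P^2}z^{\frac{Q^2}4-\Delta_1-\Delta_2}(1-z)^{\frac{Q^2}4-\Delta_1-\Delta_4}
\theta_3(q)^{3Q^2-4\sum_i\Delta_i}H(P|q),
\end{equation}
where $z=\theta_2(q)^4/\theta_3(q)^4$. The Taylor coefficients of $H$ in $q$ are
rational in $c$ and the dimensions, with poles only at $P^2=P_{m,n}^2$, $m,n\geq1$. Put
$$
(x_1,x_2,x_3,x_4)=(P_1+P_2,\,P_1-P_2,\,P_3+P_4,\,P_3-P_4),\qquad \sigma=P_1+P_3 .
$$
Let $A_{m,n}$ be the set of points $P_{r,r'}$ with $r=1-m,3-m,\ldots,m-1$ and
$r'=1-n,3-n,\ldots,n-1$.

\smallskip
{\bf (Z)} For generic complex $b$, Zamolodchikov's recursion \cite{Zam} holds as an
identity of formal series:
\begin{equation}\label{rec}
H(P|q)=1+\sum_{m,n\geq1}\frac{(16q)^{mn}R_{m,n}}{P_{m,n}^2-P^2}H(P_{m,-n}|q),\quad
R_{m,n}=\frac{\prod_{j=1}^4\prod_{p\in A_{m,n}}(x_j+p)}{2(-1)^{mn}\prod'2P_{r,r'}} .
\end{equation}
Here $\prod'$ runs over $-m<r\leq m$, $-n<r'\leq n$, omitting $(0,0)$ and $(m,n)$.
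Moreover, the coefficient of $\Delta(P)^{-1}$ in the expansion of $H$ at $P=\infty$
is a polynomial of degree at most two in $c,\Delta_1,\ldots,\Delta_4$.
This last fact is a special case of the exponentiation theorem \cite{BDK}.
\smallskip

A tilde denotes the exchange $P_2\leftrightarrow P_4$, so that
$\{\tilde x_j\}=\{\sigma-x_j\}$. Suppose that the $P_i$ are real and
\begin{equation}\label{dom0}
|x_j|<Q/2,\qquad |\tilde x_j|<Q/2,\qquad j=1,\ldots,4.
\end{equation}
Choose $\varepsilon$ with $\max(0,\sigma)<\varepsilon<Q/2+\min_jx_j$, and define
\begin{align*}
N(P)&=\frac{\prod_j\Gb(Q/2+x_j\pm P)}{\Gb(Q\pm2P)},\qquad
(\mathsf Fg)(P)=\int_0^\infty\mu(\ii y)J(P,\ii y)g(\ii y)\,dy,\\
J(P,P')&=\int_{\re\xi=-\varepsilon}S_b(-\xi\pm P)\,S_b(-\sigma-\xi\pm P')
\prod_{j=1}^4S_b(Q/2+x_j+\xi)\frac{d\xi}{\ii}.
\end{align*}

{\bf (F)} For $b<1$, $P\in\ii\R$ and $0<z<1$, the Ponsot--Teschner fusion formula holds:
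\begin{equation}\label{fus}
N(P)\F_P(z)=\big(\mathsf F[\tilde N\tilde\F(1-z)]\big)(P).
\end{equation}

It was derived in \cite{PT,Tes}. Ghosal, Remy, Sun and Sun gave a probabilistic proof
for $c>25$ in a region of the parameters; see the account in \cite{Rou}.
We shall see that an open set of parameters is all that is needed.

Convergence of the blocks for $c>25$ is known \cite{GKRV,BGKRX}. We need bounds which are
uniform in $P$ and in $b$ near $1$. We get them by treating (\ref{rec}) as a linear
system, as was done for formal series in \cite{Per}.

\smallskip
{\bf Lemma 1.} {\it (a) For $P\in\ii\R$ the function $H(P|q)$ is holomorphic in
$\re b>0$, $P_i\in\CC$, $|q|<1$. On compact sets it is bounded uniformly in $P\in\ii\R$.

(b) If $b^2$ is a positive quadratic irrational, then
$H=1+\sum c_{m,n}(q)/(P_{m,n}^2-P^2)$, where the $c_{m,n}$ are holomorphic and
$\sum|c_{m,n}|$ converges locally uniformly in $|q|<1$.}

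\smallskip
{\it Proof.} Suppose that $|2P_{r,r'}|\geq e^{-\lambda}/(|r|+|r'|)$ for all integers
$(r,r')\neq(0,0)$, with $\lambda\geq1$. Such a $\lambda$ exists in case (b). For nonreal
$b^2$ one can take $\lambda=C\ell(\im b^2)$.

The points $\omega=2P_{r,r'}$ with $-m<r\leq m$, $-n<r'\leq n$ form four translates
of $2A_{m,n}$. Pairing the factors in (\ref{rec}) gives
$16^{mn}|R_{m,n}|\leq C(m+n)\prod_{\omega\neq0}(1+C/|\omega|)$.
These points lie on $2\min(m,n)$ arithmetic progressions, each of which contributes
at most $(mne^\lambda)^C$. Hence, for any $0<\theta<1$,
$$
16^{mn}|R_{m,n}|\leq(mne^\lambda)^{C\sqrt{mn}}\leq e^{C\lambda^2}\theta^{-mn}.
$$

For $\alpha=(m,n)$ write $|\alpha|=mn$, $\Delta_\alpha=\Delta(P_{m,n})$,
$\Delta'_\alpha=\Delta(P_{m,-n})=\Delta_\alpha+|\alpha|$ and
$\rho_\alpha=(16q)^{|\alpha|}R_{m,n}$. The values $H_\alpha=H(P_{m,-n}|q)$ solve a linear
system with matrix $1-K$, where $K_{\alpha\beta}=\rho_\beta/(\Delta'_\alpha-\Delta_\beta)$,
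and with all right-hand sides equal to $1$. Each denominator is a product of two
nonzero numbers $P_{r,r'}$. So for $|q|\leq\theta^3$,
$$
\theta^{|\alpha|-|\beta|}|K_{\alpha\beta}|\leq e^{C\lambda^2}\theta^{(|\alpha|+|\beta|)/2}.
$$
By Hadamard's inequality, $D(q)=\det(1-K)$ and the first minors of the rescaled matrix
are holomorphic and bounded by
$\prod_\alpha(1+e^{C\lambda^2}\theta^{|\alpha|/2})\leq e^{C\lambda^5}$.
By Cramer's rule, $c_\alpha=\rho_\alpha H_\alpha$ satisfies
$|Dc_\alpha|\leq e^{C\lambda^5}\theta^{|\alpha|}$.

Next we show that $D$ has no zeros. Regarding $\Delta,\Delta'$ as diagonal matrices, we
have $q\partial_qK=K(\Delta'-\Delta)$ and $(\Delta'K-K\Delta)_{\alpha\beta}=\rho_\beta$.
Therefore
$$
q\partial_q\log D=-{\rm tr}\,(1-K)^{-1}(\Delta'K-K\Delta)=-\sum_\alpha c_\alpha .
$$
By (Z) this is a polynomial of bounded degree in $c,\Delta_i$. By interpolation its
coefficients are meromorphic in $|q|<1$, with simple poles. The residue of
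$\partial_q\log D$ at a given point is thus a polynomial in $c,\Delta_i$ which takes integer
values on an open set, so it is constant. For $x=(0,b/2,1/(2b),Q/2)$ all $R_{m,n}$ vanish
and $D=1$, so the constant is $0$. Hence $\log D$ is a polynomial in $c,\Delta_i$ with
coefficients holomorphic in the disc, and
$|c_\alpha|\leq e^{C\lambda^5}\theta^{|\alpha|}$. This proves (b).

For $P\in\ii\R$ we have $|P_{m,n}^2-P^2|\geq(\re Q/2)^2$. So for nonreal $b^2$ the $j$th
Taylor coefficient of $H$ is at most $\theta^{-3j}\exp(C\ell(\im b^2)^5)$ in modulus.
It is holomorphic in $b$, and $\ell(\im b^2)^5$ is locally integrable. The sub-mean value
inequality for the logarithm of its modulus gives the bound $C\theta^{-3j}$ locally
uniformly in $b$. This proves (a). \hfill$\square$

\smallskip
We also need estimates for $N$ and $J$. For $\re P\geq0$ write
$$
N(P)=\frac{\prod_j\Gb(Q/2\pm x_j+P)}{\Gb(Q+2P)\Gb(2P)}\cdot
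\frac{\prod_jS_b(Q/2+x_j-P)}{S_b(Q-2P)} .
$$
Stirling's formula $\log\Gb(Q/2+x)=-\frac12x^2\log x+\frac34x^2+O(\log|x|)$ and (\ref{S}) give
\begin{equation}\label{Nest}
|N(P)|\leq|16^{P^2}|\exp\big(C(1+|P|)\ell(\im P)\big),
\end{equation}
where $\ell$ can be dropped on $\ii\R$. For $P,P'\in\ii\R$ and $\xi=-\varepsilon+\ii\eta$,
formula (\ref{S}) bounds the logarithm of the modulus of the integrand of $J$ by
\begin{equation}\label{Jint}
2\pi\big[(\varepsilon-\sigma-Q/2)\max(|\eta|,|\im P'|)-(Q/2+\varepsilon-\sigma)|\eta|\big]+C(1+|P|).
\end{equation}
In particular $|J|\leq e^{C(1+|P|+|P'|)}$ there. To continue $J$ to $|\im P|\geq1$, or to
$|\im P'|\geq1$, add to the contour a horizontal loop of width $1$ around the poles
that have crossed it. Then (\ref{S}) gives
\begin{equation}\label{J1}
|J(P,\ii y)|\leq\exp\big(C(1+|P|)(1+|P|+|y|)\big),\qquad \im P\geq1 .
\end{equation}
If $P\in\ii\R$, $|\re P'|\leq b$ and $|\im P'|\geq1$, the loop has bounded length and
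(\ref{Jint}) grows by at most $2\pi b\min(|\eta|,|\im P'|)+C$. So for these $P'$, and
for $P'\in\ii\R$,
\begin{equation}\label{J2}
|J(P,P')|\leq Ce^{C|P|}e^{2\pi(\varepsilon-\sigma-Q/2)|\im P'|},
\qquad\text{if } b<1,\ \varepsilon-\sigma<Q/2 .
\end{equation}

By Lemma 1 and these bounds, the integral in (\ref{fus}) has a Gaussian majorant, locally
uniformly in the parameters. Both sides are analytic in $P_i$ and $z$, and continuous in $b$.
Thus (\ref{fus}) extends from an open set to the whole domain (\ref{dom0}), and to $b=1$.

\medskip

Now we introduce the Euler weight. Impose the balancing condition
\begin{equation}\label{bal}
P_1+P_2+P_3+P_4=\hat Q,
\end{equation}
put $\alpha_i=P_i-\hat Q/2$, and define
$$
E(z)=z^{2\alpha_1\alpha_2}(1-z)^{2\alpha_1\alpha_4},\qquad
(k_s,k_t,k_u)=(P_1+P_2,\,P_1+P_4,\,P_1+P_3)-\hat Q/2 ,
$$
where $\hat Q/2$ is subtracted from each entry. Let $k=|k_s|$, $l=|k_t|$, $h=|k_u|$.
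Then $\{x_j\}=\{\hat Q/2\pm k,\ k_u\pm l\}$ and $Q/2+k_u=b+\sigma$. The tilde exchanges
$k$ and $l$, and $\tilde E(1-z)=E(z)$. We assume
\begin{equation}\label{dom}
0<k,l<b,\qquad h+\max(k,l)<Q/2,
\end{equation}
which implies (\ref{dom0}).

The weight $E$ is the free boson correlator with central charge $26-c$ and dimensions
$1-\Delta_i$. For generic $k$ it is therefore the block (\ref{block}) with $b,P_i,P$
replaced by $\ii b,\ii P_i,\ii k$. This substitution turns $P_{r,r'}$ into $\ii P_{r,-r'}$
and leaves $R_{m,n}$ unchanged (cf.\ \cite{RT}). So the corresponding factor $\hat H$
is a value of the solution of
$$
\hat H(k|q)=1+\sum_{m,n\geq1}\frac{(16q)^{mn}R_{m,n}}{k^2-P_{m,-n}^2}\hat H(P_{m,n}|q).
$$
It is a product of powers of $z/(16q)$, $1-z$ and $\theta_3$, so it is holomorphic for
$|q|<1$. Since $dz=z(1-z)\theta_3^4\,dq/q$, the prefactors cancel:
\begin{equation}\label{form}
\F_P(z)E(z)\,dz=(16q)^{k^2-P^2}H(P|q)\hat H(k|q)\frac{dq}q .
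\end{equation}
Write $H\hat H=\sum_j e_j(P)q^j$. For $P\in\ii\R$ and $0<z<1$ we get
\begin{equation}\label{K}
\K_z(P):=\int_0^z\F_P(z')E(z')\,dz'=\sum_{j\geq0}\frac{(16q)^{k^2-P^2}q^je_j(P)}{k^2+j-P^2}.
\end{equation}
The next lemma removes the poles with $j\geq1$. It is a form of the no-ghost theorem \cite{LZ}.

\smallskip
{\bf Lemma 2.} {\it If $j\geq1$, then $e_j(P)=0$ for $P^2=k^2+j$.}

\smallskip
{\it Proof.} By rationality we may take $b$ transcendental and treat $k$ as a free
variable in the recursion for $\hat H$. Let $f_j(u)$ be the coefficient of $q^j$ in
$H(P|q)\hat H(k|q)$ at $P^2=u$, $k^2=u-j$. Then $f_0=1$, and $f_j(\infty)=0$ for $j\geq1$.
The poles of $f_j$ are simple and come from pairs with $mn\leq j$. The factor $H$ gives the residue
$-16^{mn}R_{m,n}f_{j-mn}(P_{m,-n}^2)$ at $u=P_{m,n}^2$. The factor $\hat H$ gives the residue
$16^{mn}R_{m,n}f_{j-mn}(u)$ at $u=P_{m,-n}^2+j$. By induction both vanish if $mn<j$. If $mn=j$,
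the two points coincide and the residues cancel. Hence $f_j=0$. \hfill$\square$

\smallskip
Let $w(P)=N(P)B(P)$, where
\begin{equation}\label{B}
B(P)=\frac{\gamma\,\Gb(Q\pm2P)}{(k^2-P^2)\,\Gb(Q\pm k\pm P)\,\Gb(Q/2+l\pm h\pm P)},
\end{equation}
and $\gamma=\Gb(Q)^2\,\Gb(Q/2+l\pm h\pm k)$. We shall prove that $\K_1=B$.
Note that $(k^2-P^2)B(P)\to1$ as $P\to k$, just as for $\K_z$.
By (\ref{G}), $\Gb(b^{-1}\pm y)/\Gb(Q\pm y)=y/(2\sin\pi by)$. Hence
\begin{equation}\label{w}
w(P)=\frac{\gamma\,S_b(b+\sigma-l\pm P)}{2(\cos2\pi bP-\cos2\pi bk)}
=\gamma\,S_b(k\pm P)S_b(b^{-1}-k\pm P)S_b(b+\sigma-l\pm P).
\end{equation}

Until Theorem 1 we make temporary assumptions: $b<1$, $b^2$ is a quadratic irrational,
$k,l,\varepsilon$ are small, $|\sigma|<\varepsilon<\min(k,l)$, and $k,l,\sigma$ are generic.

We first check that
\begin{equation}\label{Fw}
\mathsf F\tilde w=w .
\end{equation}
The double integral converges absolutely by (\ref{Jint}), since $\varepsilon<k$. Integrate over
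$y$ by (\ref{AW}) with $a=(-\sigma-\xi,\,l,\,b^{-1}-l,\,b+\sigma-k)$. Four of the resulting
factors cancel in pairs by $S_b(x)S_b(Q-x)=1$, and the $\xi$-dependent part becomes
$$
S_b(k+\xi)S_b(b^{-1}-k+\xi)S_b(b+\sigma-l+\xi)\,S_b(l-\sigma-\xi)S_b(-\xi\pm P).
$$
Now (\ref{Saal}) applies. It gives the three $P$-dependent factors of (\ref{w}) with the coefficient
$\tilde\gamma\,S_b(b+\sigma+l-k)/S_b(b+\sigma+k-l)=\gamma$, as required.

Let $W$ be the space of even meromorphic functions $g(P)$ which have at most simple poles,
all in the sets $\pm(Q/2+x_j+\Lambda)$, and which satisfy
\begin{equation}\label{W}
g(P_{m,n})=(-1)^{mn}g(P_{m,-n}),\qquad m,n\in\Z .
\end{equation}
Iteration of the second relation in (\ref{G}) gives, for $m,n\geq1$,
$$
\frac{\Gb(Q/2+x\pm P_{m,-n})}{\Gb(Q/2+x\pm P_{m,n})}=\prod_{p\in A_{m,n}}(x+p).
$$
It follows that $S_b(\xi\pm P)$ satisfies (\ref{W}), and hence so does $w$. Applying the
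same identity to the numerator of $N$, and with $(2m,2n)$ to its denominator, we find
\begin{equation}\label{NR}
\lim_{P\to P_{m,n}}(P_{m,n}^2-P^2)\,N(P_{m,-n})/N(P)=(-1)^{mn}R_{m,n}.
\end{equation}
By Lemmas 1(b) and 2, the series (\ref{K}) is meromorphic in $P$, with simple poles only at
$\pm k$ and $\pm P_{m,n}$. By (\ref{rec}), term by term,
$(P_{m,n}^2-P^2)\K_z(P)\to R_{m,n}\K_z(P_{m,-n})$ as $P\to P_{m,n}$.
So $N\K_z$ satisfies (\ref{W}), by (\ref{NR}). Its poles at $\pm k$ are those of $w$, and therefore
\begin{equation}\label{inW}
w-N\K_z\in W .
\end{equation}
The same lemmas and (\ref{Nest}) give
\begin{equation}\label{Kest}
|N(P)\K_z(P)|\leq|q^{-P^2}|\exp\big(C(1+|P|)\ell(\im P)\big),
\end{equation}
with $C$ depending on $z$.

The last ingredient is an estimate of Paley--Wiener type. Its proof uses the fact
that $J$ is an eigenfunction of an Askey--Wilson operator \cite{Rui,PT}.

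\smallskip
{\bf Lemma 3.} {\it Let $\delta>0$, and let $v\in\tilde W$ satisfy
$$
|v(P)|\leq\exp\big(\delta(\re P)^2+C(1+|\re P|)\ell(\im P)+2\pi(\sigma-k-Q/2)|\im P|\big).
$$
Then $|(\mathsf Fv)(\ii y)|\leq C\exp(-\pi^2y^2/\delta+Cy)$ for $y>0$.}

\smallskip
{\it Proof.} Put $s_\xi(P)=S_b(\xi\pm P)$ and
$$
A(P)=\frac{4\prod_j\sin\pi b(Q/2+\tilde x_j+P)}{\sin2\pi bP\,\sin\pi b(2P+b)}.
$$
There is a function $V$ such that the operator
$\mathsf Lg(P)=A(P)g(P+b)+A(-P)g(P-b)+V(P)g(P)$ satisfies, for all $\xi$,
\begin{equation}\label{Ls}
\mathsf Ls_\xi=s_{\xi-b}\prod_j2\sin\pi b(Q/2+\tilde x_j+\xi-b)+2\cos2\pi b(\sigma+\xi)\,s_\xi .
\end{equation}
Indeed, subtract the two terms containing $A$ from the right-hand side and divide by $s_{\xi-b}$.
The result is a Laurent polynomial in $e^{2\pi\ii b\xi}$. It has degree one, because
$\sum\tilde x_j=2\sigma$, and it vanishes at $\xi=b+P$ and $\xi=b-P$. So it is a multiple of
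$s_\xi/s_{\xi-b}$. This construction shows that $V$ is even and $1/b$-periodic, that it is bounded for
$|\im P|\geq1$, and that it can have only simple poles, at the poles of $A(P)$ and $A(-P)$.
Inserting (\ref{Ls}) in the definition of $J$ and shifting $\xi$ by $b$ in the first term, we get
\begin{equation}\label{eig}
\mathsf L_{P'}J(P,P')=2\cos(2\pi bP)\,J(P,P').
\end{equation}

Let $A^*$ and $\mathsf L^*$ be obtained by changing the signs of all $\tilde x_j$ in $A$,
keeping $V$. We claim that $\mathsf L^*$ preserves $\tilde W$. Let $g\in\tilde W$.
The poles of $g(P+b)$ and $g(P-b)$ which are not allowed in $\tilde W$ are zeros of $A^*(P)$ and
$A^*(-P)$, respectively. By evenness, it remains to examine the points $P_{0,n}$ and $P_{-1,n}$.

At $P_{0,n}$ the functions $A^*(P)$ and $A^*(-P)$ have opposite residues, and
$g(P_{2,n})=g(P_{-2,n})$. The same is true for $A$ and $s_\xi$, so $V$ is regular there by (\ref{Ls}).
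At $P_{-1,n}$ the functions $A$ and $A^*$ have the same residue $\kappa_n$. As $\mathsf Ls_\xi$ is
regular, the residue of $V$ is $-(-1)^n\kappa_n$, and the pole of $\mathsf L^*g$ cancels by (\ref{W}).
Finally, $\mathsf L^*g$ satisfies (\ref{W}) because the coefficients are $1/b$-periodic.
For $m=-1$ the value $\mathsf L^*g(P_{m,n})$ contains the extra term
$\kappa_n\big(g'(P_{1,n})-(-1)^ng'(P_{-1,n})\big)$, which is also multiplied by $(-1)^n$
under $n\to-n$, since $g'$ is odd. This proves the claim.

The coefficients of $\mathsf L^*$ are bounded by $e^{C\ell(\im P)}$. Hence, for $|\re P|\leq b$,
$$
|\mathsf L^{*n}v(P)|\leq\exp\big(\delta b^2n^2+C(n+1)\ell(\im P)+2\pi(\sigma-k-Q/2)|\im P|\big).
$$
These functions are holomorphic in a fixed disc around $0$. So on $\ii\R$ the factor $\ell$
can be dropped, by the sub-mean value inequality.

Now take $g=\mathsf L^{*n}v$ and $P\in\ii\R$. The function $\mu(P')A(P')J(P,P'+b)g(P')$ is
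holomorphic for $-b\leq\re P'\leq0$. Indeed, the poles of $\mu A$ lie outside this strip, since $b<1$.
The poles of $J(P,\cdot)$ lie in $\pm(Q/2-\tilde x_j+\Lambda)$, and those poles of the last two factors
which fall in the strip are zeros of $A$. By (\ref{J2}) and $\varepsilon<k$, the function decays
exponentially in the strip. Also $\mu(P'-b)A(P'-b)=\mu(P')A^*(-P')$.
Shifting the contour by $b$ and using evenness and (\ref{eig}), we obtain
$\mathsf F\mathsf L^*g=2\cos(2\pi bP)\,\mathsf Fg$. By (\ref{J2}) again,
$$
|(\mathsf Fv)(\ii y)|=\frac{|(\mathsf F\mathsf L^{*n}v)(\ii y)|}{(2\cosh2\pi by)^n}
\leq C\exp(\delta b^2n^2+Cn+Cy-2\pi bny).
$$
It remains to take $n=\lfloor\pi y/(\delta b)\rfloor$. \hfill$\square$

\smallskip
We can now evaluate the integral. Multiply (\ref{fus}) by $E$ and integrate over $(z,1)$.
By the tilded version of (\ref{form}) and the condition $l>0$, the double integral converges
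absolutely. Thus $\K_1(P)$ exists for $P\in\ii\R$, and
\begin{equation}\label{split}
N\K_1=N\K_z+\mathsf F[\tilde N\tilde\K_{1-z}].
\end{equation}
Consider the difference $U=w-N\K_1$. By (\ref{Fw}) and (\ref{split}),
$$
U=\mathsf Fv-N\K_z,\qquad v=\tilde w-\tilde N\tilde\K_{1-z}.
$$
Let $e^{-\delta}$ be the nome of $1-z$, so that $q=e^{-\pi^2/\delta}$.
By (\ref{inW}), (\ref{Kest}), (\ref{w}) and (\ref{S}), the function $v$ satisfies the
hypotheses of Lemma 3. Hence $|U(\ii y)|\leq C\exp(-\pi^2y^2/\delta+Cy)$ for $y\geq1$.
But $U$ does not depend on $z$, and $\delta\to0$ as $z\to0$. So $U(\ii y)$ decays faster
than any Gaussian.

On the other hand, (\ref{split}), (\ref{Kest}) and (\ref{J1}) show that $U$ continues
holomorphically to $\im P\geq1$ and is bounded there by $e^{C|P|^2}$.
In the variable $-(P-\ii)^2$ it is of exponential type in the right half-plane and decays
faster than any exponential on the positive axis. By the Phragm\'en--Lindel\"of theory,
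such a function vanishes. Thus $\K_1=B$.

Finally, by (\ref{split}) and Lemma 1(a), both sides of this equality are real analytic in
$k,l,k_u$ on the convex domain (\ref{dom}) and continuous in $b$. This removes the
temporary assumptions and proves the following statement.

\smallskip
{\bf Theorem 1.} {\it Let $0<b\leq1$, and let real $P_1,\ldots,P_4$ satisfy (\ref{bal}) and
(\ref{dom}). Then for all $P\in\ii\R$
\begin{equation}\label{beta}
\int_0^1\F_P(z)E(z)\,dz=\frac{\Gb(Q)^2}{k^2-P^2}\,
\frac{\Gb(Q\pm2P)}{\Gb(Q\pm k\pm P)}\,
\frac{\Gb(Q/2+l\pm h\pm k)}{\Gb(Q/2+l\pm h\pm P)} .
\end{equation}}

The right-hand side contains Euler's beta function. Take the values $P_4=-b$, $P=k_s-b$,
$k_t<0$, which lie outside the range of the theorem. The block is then a product of powers, and the
integrand is $z^{\beta_1-1}(1-z)^{\beta_2-1}$ with $\beta_1=2bk_s-b^2$, $\beta_2=-2bk_t-b^2$.
By (\ref{G}) the right-hand side of (\ref{beta}) collapses to
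$\Gamma(\beta_1)\Gamma(\beta_2)/\Gamma(\beta_1+\beta_2)$.

\medskip

We pass to the string amplitude. Assume from now on that
\begin{equation}\label{dom2}
0<k,l,h<b,\qquad k+l,\ k+h,\ l+h<Q/2 .
\end{equation}
Let $N_-$ be $N$ with the signs of all $P_i$ reversed, and define
\begin{equation}\label{Z}
Z(z)=\int_0^\infty\mathcal C(\ii y)|\F_{\ii y}(z)|^2dy,\qquad
\mathcal C(P)=\mu NN_-=\frac{\prod_j\Gb(Q/2\pm x_j\pm P)}{\Gb(\pm2P)\Gb(Q\pm2P)} .
\end{equation}
Up to a normalization factor for each external field, $\mathcal C$ is the product of two DOZZ
structure constants and $Z$ is the Liouville four-point function. For $b<1$ it agrees with the
probabilistic correlation function \cite{GKRV}. The tree-level amplitude is
$$
\mathcal A=\int_\CC|E(z)|^2Z(z)\,d^2z,\qquad d^2z=d\,\re z\;d\,\im z .
$$

The shift $\xi\to\xi+\sigma$ shows that reversing the signs of the $P_i$ and applying the
tilde turns $J(P,P')$ into $J(P',P)$. Applying (\ref{fus}) twice, with Fubini's theorem, we get
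the usual crossing relation
\begin{equation}\label{cross}
\int_0^\infty\mathcal C\,\F_{\ii y}(z)\F_{\ii y}(z')\,dy
=\int_0^\infty\tilde{\mathcal C}\,\tilde\F_{\ii y}(1-z)\tilde\F_{\ii y}(1-z')\,dy .
\end{equation}
It holds for $0<z,z'<1$, and by Lemma 1(a) it continues to $\im z\geq0\geq\im z'$ with $z,z'\neq0,1$.

We reduce $\mathcal A$ to (\ref{beta}) by a Hilbert space version of the
Kawai--Lewellen--Tye relation \cite{KLT}. Regard $\phi(z)=\F_{\ii y}(z)E(z)$ as a holomorphic
function on the upper half-plane with values in $L^2(\R_+,\mathcal C\,dy)$. Take the scalar product
antilinear in the first argument. Since $Z(\bar z)=Z(z)$, we have
$\mathcal A=2\int_{\im z>0}\|\phi\|^2d^2z$.

The map $z\to z/(z-1)$ is $q\to-q$. By (\ref{rec}), changing the sign of $q$ in $H$ and $\hat H$
is the same as exchanging $P_3$ and $P_4$. This exchanges $l$ and $h$ and preserves $\mathcal C$.
Together with (\ref{form}) and (\ref{cross}), this shows that $\|\phi(z)\|$ is
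$O(|z|^{k^2-1})$, $O(|1-z|^{l^2-1})$ and $O(|z|^{-h^2-1})$ near $0$, $1$ and $\infty$.
Hence $\mathcal A$ converges, and $G(z)=\int_0^z\phi$ is continuous on the closed half-plane,
including $\infty$. By Theorem 1,
$$
G(1)=B(\ii y),\qquad G(\infty)=e^{\pi\ii(k^2+y^2)}B'(\ii y),
$$
where $B'$ is $B$ with $l$ and $h$ exchanged.

If $z,z'$ lie in the same one of the intervals $(-\infty,0)$, $(0,1)$, $(1,\infty)$, then
$\langle\phi(z'),\phi(z)\rangle$ is real. For the first two intervals this follows from (\ref{form}),
since the phase of $\phi$ depends only on $y$. For the third it follows in the same way from (\ref{cross}).
Stokes' theorem gives $\mathcal A=\int_\R\im\langle G,dG\rangle$. By the reality just noted,
an interval $(z_1,z_2)$ among the three contributes $\im\langle G(z_1),G(z_2)\rangle$.
Since $G(0)=0$,
$$
\mathcal A=\im\langle G(1),G(\infty)\rangle
=\int_0^\infty\mathcal C(\ii y)B(\ii y)B'(\ii y)\sin\pi(k^2+y^2)\,dy .
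$$

Put $a=Q/2-l-h$ and let $\gamma'$ be $\gamma$ with $l$ and $h$ exchanged. The second relation
in (\ref{G}) gives $\mathcal CBB'=\gamma\gamma'\mu(P)S_b(\pm k\pm P)S_b(a\pm P)$. Moreover,
$$
\mu(P)S_b(\pm k\pm P)=-\varphi_b(P)\varphi_{1/b}(P),\qquad
\varphi_b(P)=\frac{\sin2\pi bP}{\cos2\pi bP-\cos2\pi bk}.
$$
Hence $\mathcal A=\gamma\gamma'\,\im I(a)$, where
$$
I(a)=-\frac1{2\ii}\int_{-\ii\infty}^{\ii\infty}
\varphi_b(P)\varphi_{1/b}(P)\,S_b(a\pm P)\,e^{\pi\ii(k^2-P^2)}dP .
$$
Rotate the contour about the origin by a small positive angle. The integrand then has
Gaussian decay, so $I(a)$ is analytic for all $a>0$.

Let $g(P)=S_b(a+b/2\pm P)e^{-\pi\ii P^2}$. The difference equation for $S_b$ gives
\begin{align*}
S_b(a+b\pm P)&=2(\cos2\pi bP-\cos2\pi ba)\,S_b(a\pm P),\\
g(P+b/2)-g(P-b/2)&=2e^{-\pi\ii(ba+b^2/4)}\sin(2\pi bP)\,S_b(a\pm P)e^{-\pi\ii P^2}.
\end{align*}
Therefore
\begin{multline*}
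I(a+b)-2(\cos2\pi bk-\cos2\pi ba)I(a)\\
=-\frac{e^{\pi\ii(ba+b^2/4+k^2)}}{2\ii}\int\varphi_{1/b}(P)\big(g(P+b/2)-g(P-b/2)\big)dP .
\end{multline*}
The function $\varphi_{1/b}$ is $b$-periodic, so the last integral is $2\pi\ii$ times the sum of the residues of
$\varphi_{1/b}(P+b/2)g(P)$ in $|\re P|<b/2$. The poles are at $\pm(k-b/2)$, and the residues add up to
$-(b/\pi)g(k-b/2)$. Thus the right-hand side equals
$$
2b\,e^{\pi\ii b(a+k)}\sin\pi b(a-k)\,S_b(a\pm k),
$$
whose imaginary part is $\frac b2S_b(a+b\pm k)$. Consequently the function
$\im I(a)/S_b(a\pm k)-a/2$ has period $b$. The same computation shows that it has period $1/b$.
For irrational $b^2$ it is therefore constant. At $a=k$ it equals $-k/2$, because $S_b(a-k)$
has a pole there. By continuity in $b$,
$$
\im I(a)=\tfrac12(a-k)\,S_b(a\pm k),\qquad 0<a<Q/2,
$$
for all $0<b\leq1$. Since
$\gamma\gamma'S_b(a\pm k)=\Gb(Q)^4\,\Gb(Q/2\pm k\pm l\pm h)$, we have reached the main result.

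\smallskip
{\bf Theorem 2.} {\it Let $0<b\leq1$, and let real $P_1,\ldots,P_4$ satisfy (\ref{bal}) and
(\ref{dom2}). Then the amplitude converges absolutely, and
\begin{equation}\label{main}
\int_\CC|E(z)|^2Z(z)\,d^2z=
\frac{\Gb(Q)^4}{2\prod_{i=1}^4\Upsilon_b(b+2P_i)}
\Big(\frac Q2-|k_s|-|k_t|-|k_u|\Big),
\end{equation}
where $\Upsilon_b(x)=1/(\Gb(x)\Gb(Q-x))$.}

\smallskip
Here we used that the eight numbers $\pm k\pm l\pm h$ coincide with the numbers $\pm(2P_i-\hat Q/2)$.
The product of the $\Upsilon_b$ only changes the normalization of the external fields,
and the piecewise linear factor is the one predicted in \cite{DK}.

Consider the case $b=1$, i.e., $c=25$, where $\Gamma_1(2)^2=2\pi$. Let $P_1=\ii\omega_1/2$ and
$P_j=-\ii\omega_j/2$ for $j=2,3,4$, with $\omega_1=\omega_2+\omega_3+\omega_4$.
Take $\omega_j\in\ii\R_{>0}$ and $|\omega_1|<1$. Then $k+l+h=-\ii\omega_1$. In the normalization
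$Z_0=\pi^{-1}\prod_{j=1}^4\omega_j\Upsilon_1(1+\ii\omega_j)\cdot Z$, formula (\ref{main}) reads
$$
\int_\CC|z|^{\omega_1\omega_2}|1-z|^{\omega_1\omega_4}Z_0(z)\,d^2z
=2\pi\,\omega_1\omega_2\omega_3\omega_4\,(1+\ii\omega_1).
$$
Continued to real energies, this is the matrix model amplitude for $1\to3$ scattering
\cite{MPR}, whose agreement with the worldsheet integral was tested numerically in \cite{BRY}.

Our results are limited to four points on the sphere. It is natural to look for multiple
versions of (\ref{beta}), which should govern the amplitudes with more external states.
One can also replace $E$ by a general block with central charge $26-c$, as the Virasoro
minimal string \cite{CEMR} requires. Lemma 2 already holds in that generality.

\end{document}
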